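\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The separation distance of Gauss space]{The separation distance of Gauss space and a sharp comparison theorem for several subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How far apart can $k+1$ subsets of prescribed Gaussian measures be? For $k=1$ the answer is the Gaussian isoperimetric inequality. We answer the question for every $k$ and all measures, in every dimension $n\geq k$: an optimal family is obtained by pulling apart the cells of a simplicial partition. The same bound holds on closed manifolds of nonnegative sectional curvature satisfying $\CD(1,\infty)$. The Gaussian multi-bubble inequality is the limiting case in which the distances tend to zero.
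\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d,\mu)$ be a metric space with a Borel probability measure. Gromov's \emph{separation distance} \cite[Chapter $3\frac12$]{gromov} is
\[
\Sep(X;\kappa_0,\dots,\kappa_k):=\sup\Big\{\min_{i\neq j}d(A_i,A_j)\ \Big|\ \mu(A_i)\geq\kappa_i\text{ for all }i\Big\},
\]
where $A_0,\dots,A_k$ are Borel subsets. It describes concentration of measure for several subsets, and it is bounded in terms of the $k$th eigenvalue of the Laplacian (\cite{cgy}). In this paper we compute it for the standard Gaussian measure $\gamma_n$ on $\R^n$.

Let $Z_0,\dots,Z_k$ be independent standard normal variables. For $r\geq0$ and $x\in\R^{k+1}$ put
\[
g_i(r,x):=\mathbb{P}\big(Z_i+x_i\geq Z_j+x_j+r/\sqrt2\ \text{ for all }j\neq i\big).
\]
Let $S(\kappa_0,\dots,\kappa_k)$ be the supremum of those $r\ge0$ for which some $x$ satisfies $g_i(r,x)\geq\kappa_i$ for all $i$.

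\begin{thm}\label{main}
Let $k\geq1$, and let $\kappa_0,\dots,\kappa_k>0$ satisfy $\sum_i\kappa_i<1$. For every $n\geq k$ we have
\[
\Sep((\R^n,\gamma_n);\kappa_0,\dots,\kappa_k)=S(\kappa_0,\dots,\kappa_k).
\]
If $(M,\mu)$ is a closed weighted Riemannian manifold of nonnegative sectional curvature satisfying $\CD(1,\infty)$, then
\[
\Sep((M,\mu);\kappa_0,\dots,\kappa_k)\leq S(\kappa_0,\dots,\kappa_k).
\]
\end{thm}

Here $M$ is connected and $\mu=e^{-V}\mathrm{vol}$ is a probability measure with $V$ smooth. The condition $\CD(K,\infty)$ means $\mathrm{Ric}+\mathrm{Hess}\,V\geq K$.

Our proof needs a more general statement, in which the distance depends on the pair. A \emph{configuration} $(p,b)$ consists of distinct points $p_0,\dots,p_k$ in some $\R^N$ and real numbers $b_0,\dots,b_k$. It divides $\R^N$ into the convex cells
\[
L_i:=\{y\in\R^N\mid \ip{y}{p_i}+b_i\geq\ip{y}{p_j}+b_j\text{ for all }j\}.
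\]
We pull the cells apart by setting
\[
D_i:=p_i+L_i,\qquad m_i(p,b):=\gamma_N(D_i).
\]
For $y\in L_i$ and $y'\in L_j$ we have $\ip{y-y'}{p_i-p_j}\geq0$, so that $d(D_i,D_j)\geq|p_i-p_j|$. No such family can be improved in all of its members at once:

\begin{thm}\label{general}
Let $(M,\mu)$ be either $(\R^n,\gamma_n)$ with any $n$, or a closed manifold as in Theorem \ref{main}. Let $(p,b)$ be a configuration. If Borel subsets $A_0,\dots,A_k\subseteq M$ satisfy $d(A_i,A_j)\geq|p_i-p_j|$ for all $i\neq j$, then
\[
\mu(A_i)\leq m_i(p,b)\quad\text{for at least one }i.
\]
\end{thm}

For $k=1$ these theorems are the isoperimetric inequalities of Sudakov--Tsirelson \cite{st}, Borell \cite{borell} and Bakry--Ledoux \cite{bl}. For $k\geq2$ there are estimates in terms of eigenvalues by Chung--Grigor'yan--Yau \cite{cgy}, Funano \cite{funano} and Gozlan--Herry \cite{gh}. The last paper also raises the question of a Gaussian form of concentration for several sets. As far as we know, the exact value was unknown even for three sets of equal measure in the Gaussian plane.

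The closest sharp result is the Gaussian multi-bubble theorem of E.~Milman and Neeman \cite{mn}: simplicial partitions have the least perimeter among partitions of $\R^n$ into $k+1\leq n+1$ cells of given measures. The recent preprint \cite{clusters} extends this perimeter inequality to weighted manifolds, without using regularity of minimizers. For two sets, the inequality at a positive distance follows from the perimeter inequality by integrating over parallel sets. For three or more sets the neighborhoods of the $D_i$ do not form partitions, and we know of no such deduction. The converse deduction is easy; see Remark \ref{rem}(2).

\begin{rem}\label{rem}
(1) Suppose that $k+1$ sets of measure at least $\kappa$ are at mutual distances at least $r$. Theorem \ref{general}, applied to a regular simplex and $b=0$, gives
\[
\kappa\leq\mathbb{P}\Big(Z_0-\max_{1\leq j\leq k}Z_j\geq\frac r{\sqrt2}\Big)\leq\exp\Big(-\frac{k\,r^2}{4(k+1)}\Big).
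\]
The first inequality is optimal. The second follows by replacing the maximum by the average.

(2) Given a partition of $M$ into $k+1$ cells, remove from each cell the points within distance $r/2$ of the other cells. The remaining sets are $r$-separated, so Theorem \ref{main} bounds the removed measure from below. Dividing by $r$ and letting $r\to0$ gives the inequality of \cite{mn} for the Minkowski content of the interface. Our proof does not use \cite{mn}. Unlike \cite{mn}, we do not characterize the cases of equality.

(3) The measures $\kappa_i$ need not be equal. This contrasts with noise stability, for which simplicial partitions with unequal measures are not optimal (\cite{hmn}).

(4) Theorem \ref{general} passes to $1$-Lipschitz images of $(M,\mu)$, by taking preimages. By Caffarelli's contraction theorem \cite{caf} it therefore holds for all probability measures $e^{-V}dx$ on $\R^n$ with $\mathrm{Hess}\,V\geq1$.
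\end{rem}

The plan of the proof comes from Funano \cite{funano}. To reduce the number of subsets in a separation inequality, he attaches an extremal $1$-Lipschitz function to each pair of subsets. From these he obtains a coupling whose displacement is comparable to the distance between two of the subsets, and he contradicts the curvature-dimension condition along this coupling. We choose the Lipschitz functions for all pairs, together with the configuration, by a single variational problem. The displacements then equal the distances up to an arbitrarily small error, and no constant is lost. Section \ref{proof} describes the idea further.

\section{Preliminaries}

\subsection{Curvature and transport}

We use three standard facts about a closed weighted manifold $(M,\mu)$.

First, suppose that the sectional curvature is nonnegative, and that minimal geodesics from $x$ to $y$ and from $x$ to $z$ meet at the angle $\alpha$. Toponogov's theorem (\cite{ce}) says that
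\begin{equation}\label{top}
d(y,z)^2\leq d(x,y)^2+d(x,z)^2-2\,d(x,y)\,d(x,z)\cos\alpha.
\end{equation}

Second, let $P_t$ be the semigroup generated by $\Delta-\ip{\nabla V}{\nabla\,\cdot\,}$. The condition $\CD(K,\infty)$ is equivalent to the $K$-convexity of the entropy along Wasserstein geodesics, and also to the following property (\cite{vrs}, \cite{bgl}):
\begin{equation}\label{heat}
e^{Kt}P_tu\text{ is $1$-Lipschitz whenever $u$ is $1$-Lipschitz and $t\ge0$.}
\end{equation}

Third, let $\nu,\nu'$ be finite measures of equal mass, and suppose that $u$ maximizes $\int u\,d(\nu-\nu')$ among $1$-Lipschitz functions. By Kantorovich--Rubinstein duality (\cite{villani}), some coupling of $\nu$ and $\nu'$ is concentrated on $\{(x,y)\mid u(x)-u(y)=d(x,y)\}$.

\subsection{The model}

For a configuration we write
\[
r_{ij}:=|p_i-p_j|,\qquad n_{ij}:=(p_i-p_j)/r_{ij}.
\]
The cells $L_i$ overlap only in null sets, and $m_i$ is continuous in $(p,b)$. The numbers $m_i$ do not change if we embed $\R^N$ in a larger Euclidean space, add a constant to all $b_i$, or replace $(p_i,b_i)$ by $(p_i+v,b_i+\ip v{p_i})$. We call the last two operations \emph{normalization}.

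Let $\varphi$ be the density of $\gamma_N$. Let $\sigma_{ij}$ be the integral of $\varphi$ over the face $p_i+(L_i\cap L_j)$ of $D_i$, with respect to $(N-1)$-dimensional measure. Since the face lies in a hyperplane, $\sigma_{ij}\leq1$.

\begin{lem}\label{model}
Let $p_0,\dots,p_k$ be affinely independent and let $\lambda_0,\dots,\lambda_k>0$. Assume that $b$ is a critical point of $\sum_i\lambda_im_i(p,\cdot)$. Then $G_{ij}:=\lambda_i\sigma_{ij}$ is symmetric, and the following hold.
\begin{enumerate}
\item The derivative of $\sum_i\lambda_im_i$ along any variation of $p$ equals $-\sum_{i<j}G_{ij}\dot r_{ij}$.
\item For $w\in\R^N$ put $b^w_j:=b_j+\ip w{p_j}$ and $m_i(w):=m_i(p,b^w)$. At $w=0$,
\[
\lambda_i\nabla_wm_i=\sum_{j\neq i}G_{ij}n_{ij},\qquad\sum_i\lambda_i\Delta_wm_i=\sum_{i<j}G_{ij}r_{ij}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We have $D_i=\{v_{ij}\geq0\text{ for all }j\neq i\}$, where
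\[
v_{ij}(z):=\ip{z-p_i}{n_{ij}}+(b_i-b_j)/r_{ij},\qquad v_{ij}+v_{ji}=-r_{ij}.
\]
For fixed $i$ the vectors $n_{ij}$ are linearly independent. Hence all $\sigma_{ij}$ are positive and $m_i$ is smooth. Along any variation of $(p,b)$,
\begin{equation}\label{firstvar}
\dot m_i=\sum_{j\neq i}\int_{L_i\cap L_j}\dot v_{ij}(p_i+y)\,\varphi(p_i+y)\,dy,
\end{equation}
where $\dot v_{ij}$ is the derivative with $z$ fixed.

Put $\omega_i:=\exp(|p_i|^2/2-b_i)$. Then $\omega_i\varphi(p_i+y)=\varphi(y)\exp(-\ip y{p_i}-b_i)$, so that
\[
\omega_i\varphi(p_i+y)=\omega_j\varphi(p_j+y)\quad\text{on }L_i\cap L_j.
\]
In particular $\omega_i\sigma_{ij}$ is symmetric. Criticality in the direction $\dot b_i=\lambda_i/\omega_i$ gives
\[
\sum_{i<j}\frac{\omega_i\sigma_{ij}}{r_{ij}}\Big(\frac{\lambda_i}{\omega_i}-\frac{\lambda_j}{\omega_j}\Big)^2=0.
\]
Thus $\lambda_i/\omega_i$ does not depend on $i$, and
\begin{equation}\label{match}
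\lambda_i\varphi(p_i+y)=\lambda_j\varphi(p_j+y)\quad\text{on }L_i\cap L_j.
\end{equation}
This proves the symmetry of $G$.

The function $\dot v_{ij}$ is affine, and its gradient $\dot n_{ij}$ is orthogonal to $p_i-p_j$. Therefore
\[
\dot v_{ij}(p_i+y)+\dot v_{ji}(p_j+y)=(\dot v_{ij}+\dot v_{ji})(p_j+y)=-\dot r_{ij}.
\]
Together with (\ref{firstvar}) and (\ref{match}) this gives (1).

Replacing $b$ by $b^w$ translates the cells by $-w$, so $m_i(w)=\int_{D_i}\varphi(z-w)\,dz$. At $w=0$ the divergence theorem gives $\nabla_wm_i=\sum_{j\ne i}\sigma_{ij}n_{ij}$ and
\[
\Delta_wm_i=\sum_{j\neq i}\int_{L_i\cap L_j}\ip{p_i+y}{n_{ij}}\,\varphi(p_i+y)\,dy.
\]
Since $\ip{p_i+y}{n_{ij}}+\ip{p_j+y}{n_{ji}}=r_{ij}$, (2) follows from (\ref{match}).
\end{proof}

\subsection{Thin layers}

Let $u$ be a $1$-Lipschitz function on a closed weighted manifold $(M,\mu)$. We call $x$ an \emph{$r$-regular point} of $u$ if $u$ is differentiable at $x$ and some $y$ satisfies $u(x)-u(y)=d(x,y)\geq r$. In that case $u$ decreases at unit rate along any minimal geodesic from $x$ to $y$. Hence $|\nabla u(x)|=1$, and the geodesic starts in the direction $-\nabla u(x)$.

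\begin{lem}\label{layer}
Let $r>0$ and $0<\theta<1$. There are constants $C_r$ and $C_{r,\theta}$, depending also on $(M,\mu)$, such that the following hold for all $1$-Lipschitz functions $u,v$ and all $\eta>0$.
\begin{enumerate}
\item The set of $r$-regular points of $u$ at which $0<u<\eta$ has measure at most $C_r\eta$.
\item The set of points which are $r$-regular for both $u$ and $v$, and at which $0<u,v<\eta$ and $|\ip{\nabla u}{\nabla v}|\leq\theta$, has measure at most $C_{r,\theta}\eta^2$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $r$ is less than half the injectivity radius. Sliding $y$ along a minimal geodesic, we may also assume that $d(x,y)=r$. The function $u(y)+d(y,\cdot)$ lies above $u$, touches it at $x$, and has uniformly bounded second derivatives near $x$. So we can cover $M$ by finitely many small closed coordinate balls, in each of which
\begin{equation}\label{semi}
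u(x')\leq u(x)+du_x(x'-x)+C_0|x'-x|^2
\end{equation}
for every $r$-regular point $x$ of $u$ and every $x'$. The same holds for $v$.

Consider the part of the set in (2) that lies in one of these balls. The linear maps $T_x:=(du_x,dv_x)$ belong to a compact family of surjections onto $\R^2$, which is determined by $\theta$ and the chart. Hence there is $c>0$ such that each $T$ in this family satisfies $|Tz|_\infty\geq c|z|$ on some $2$-plane $\Pi_T$.

Divide the set into Borel pieces of diameter at most $c/(4C_0)$, on each of which $\|T_x-T\|\leq c/4$ for a fixed $T$ in the family. The number of pieces can be bounded independently of $u,v,\eta$. If $x,x'$ lie in the same piece, then (\ref{semi}), applied at $x$ and at $x'$, gives
\[
|T(x'-x)|_\infty\leq\eta+\tfrac c2|x'-x|.
\]
Each translate of $\Pi_T$ thus meets the piece in a set of diameter at most $2\eta/c$. Fubini's theorem gives (2). For (1), use $T_x=du_x$ and lines in place of planes.
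\end{proof}

\section{Proof of Theorems \ref{main} and \ref{general}}\label{proof}

Both theorems follow from the case of a strict curvature bound.

\begin{thm}\label{key}
The conclusion of Theorem \ref{general} holds for every closed weighted manifold of nonnegative sectional curvature which satisfies $\CD(K,\infty)$ with $K>1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{general}]
Suppose that $\mu(A_i)>m_i(p,b)$ for all $i$. If $M$ is closed, multiply its distance function and $(p,b)$ by a number $s<1$. For $s$ near $1$ the strict inequalities persist, and the new space satisfies $\CD(s^{-2},\infty)$. This contradicts Theorem \ref{key}.

Now let $M=\R^n$. The $l$-dimensional sphere of radius $\sqrt{l-1}$ has positive sectional curvature and satisfies $\CD(1,\infty)$. Its projection to the first $n$ coordinates is $1$-Lipschitz. As $l\to\infty$, the image of the uniform measure tends to $\gamma_n$ in total variation (\cite{df}). For large $l$ the preimages of the $A_i$ contradict the closed case.
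\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $e_0,\dots,e_k$ be the standard basis of $\R^{k+1}$. For $r>0$, the configuration $p_i=re_i/\sqrt2$, $b_i=rx_i/\sqrt2$ has $r_{ij}=r$ and $m_i=g_i(r,x)$. Its sets $D_i$ are invariant under translation along $(1,\dots,1)$. They therefore give subsets of $\R^k$, and of $\R^n$ for $n\geq k$, with the same measures and distances. Hence $\Sep\geq S$ for $(\R^n,\gamma_n)$.

Suppose that $\Sep>r>S$ for one of the spaces in the theorem. On the simplex $\{t_i\geq0,\ \sum_it_i=1\}$ consider the functions
\[
f_i(t):=\kappa_i^{-1}\,\mathbb{P}\big(t_ie^{Z_i}\geq e^{r/\sqrt2}\,t_je^{Z_j}\text{ for all }j\neq i\big).
\]
They are continuous, and $f_i(t)>0$ if and only if $t_i>0$. So each $t$ lies in one of the closed sets $\{f_i=\max_jf_j\}$ with $t_i>0$. By the Knaster--Kuratowski--Mazurkiewicz lemma these $k+1$ sets have a common point $t$, and all its coordinates must be positive.

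With $x_i=\log t_i$ we get $g_i(r,x)=\theta\kappa_i$ for all $i$ and some $\theta>0$. Since $r>S$, we have $\theta<1$. Since $\Sep>r$, there are $r$-separated sets with $\mu(A_i)\geq\kappa_i>g_i(r,x)$. This contradicts Theorem \ref{general}.
\end{proof}

Here is the idea behind Theorem \ref{key}. We describe a separated family by one $1$-Lipschitz function $u_{ij}$ for each pair, just as the $v_{ij}$ describe the model. We then take the worst counterexample, with both the functions and the configuration free to vary. Extremality in $u_{ij}$ couples the boundary of the $i$th set to that of the $j$th set along segments of length about $r_{ij}$.

Next we add $\ip w{n_{ij}}$ to both $u_{ij}$ and $v_{ij}$. Extremality in $p$ makes the first variations of the two families agree, up to a small error. On average over $w$, the second variation in $M$ is at least $K$ times that of the model. Here the curvature-dimension condition controls the faces and Toponogov's theorem controls the corners. So the counterexample was not the worst one.

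Variations with constant normal speed on each face are also central in \cite{mn}, and the sign at the corners is the one behind Slepian's lemma \cite{slepian}. Klartag \cite{klartag} used $L^1$ transport to replace regularity theory in isoperimetric problems.

We first show that a counterexample with the least number of subsets cannot degenerate, because otherwise we could discard a subset or merge two of them.

\begin{lem}\label{reduce}
Let $(M,\mu)$ be a closed weighted manifold and let $k\geq1$. Assume that the conclusion of Theorem \ref{general} holds on $M$ for all configurations of at most $k$ points. Given $N$ and $\tau>0$, there is $c>0$ with the following property. Let $(p,b)$ be a configuration of $k+1$ points in $\R^N$ with $|p_0|\leq1$ and $b_0=0$. If there are Borel sets with $d(A_i,A_j)\geq r_{ij}$ for all $i\neq j$ and $\mu(A_i)\geq m_i+\tau$ for all $i$, then
\[
m_i\geq c,\qquad|b_i|\leq1/c,\qquad c\leq r_{ij}\leq\diam M.
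\]
\end{lem}

\begin{proof}
The sets are nonempty, so $r_{ij}\leq R:=\diam M$.

Discard the index $j$. The new $i$th cell is contained in $L_i\cup L_j$. The Cauchy--Schwarz inequality gives $\gamma_N(E+v)\leq e^{|v|^2/2}\gamma_N(E)^{1/2}$ for every Borel set $E$. By assumption some $i\neq j$ therefore satisfies
\[
m_i+\tau\leq\mu(A_i)\leq m_i+\gamma_N(p_i+L_j)\leq m_i+e^{R^2/2}m_j^{1/2}.
\]
Thus $m_j\geq\tau^2e^{-R^2}$ for every $j$. It follows that each $L_i$ meets a fixed ball $\{|y|\leq R_1\}$. The definition of $L_i$ then gives $b_j-b_i\leq RR_1$ for all $i,j$, which bounds $b$.

Suppose that there is no uniform lower bound for the $r_{ij}$. Then there are examples $(p^\nu,b^\nu,A^\nu)$ such that $(p^\nu,b^\nu)$ converges to some $(p,b)$ in which two points coincide. Group the indices according to the value of $p_i$. For a group $I$ let $\bar p_I$ be this value, and put $\bar b_I:=\max_{i\in I}b_i$. Then $(\bar p,\bar b)$ is a configuration of at most $k$ points. Almost every point of its cell $\bar L_I$ lies in $\bigcup_{i\in I}L_i^\nu$ for all large $\nu$. By dominated convergence,
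\[
\sum_{i\in I}m_i(p^\nu,b^\nu)=\sum_{i\in I}\int_{L^\nu_i}\varphi(p_i^\nu+y)\,dy\longrightarrow m_I(\bar p,\bar b).
\]
Fix $s<1$ such that $m_I(s\bar p,s\bar b)<m_I(\bar p,\bar b)+\tau/2$ for all $I$. For large $\nu$ the sets $B_I:=\bigcup_{i\in I}A_i^\nu$ satisfy $d(B_I,B_{I'})\geq s|\bar p_I-\bar p_{I'}|$. Since the $A^\nu_i$ are disjoint, they also satisfy $\mu(B_I)>m_I(s\bar p,s\bar b)$ for all $I$. This contradicts the assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
We argue by induction on $k$. For $k=0$ we have $m_0=1$, and there is nothing to prove. Let $k\geq1$. Suppose that sets $A_0,\dots,A_k$ and a configuration $(p^*,b^*)$ in $\R^{N_0}$ violate the conclusion. After shrinking the configuration slightly, we may assume that $d(A_i,A_j)>|p^*_i-p^*_j|$ for all $i\neq j$.

Put $N:=N_0+k+1$. For $0<\e<1$, let $\mathcal C_\e$ be the set of configurations in $\R^N=\R^{N_0}\times\R^{k+1}$ with
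\[
p_i=(p_i',\e e_i),\qquad p_i'\in\R^{N_0},
\]
and with $b$ arbitrary. Such points are always affinely independent. By continuity there are $\delta,\eta_0>0$ such that, for all small $\e$, the member of $\mathcal C_\e$ with $p'=p^*$ and $b=b^*$ satisfies
\begin{equation}\label{start}
d(A_i,A_j)\geq r_{ij}+2\eta_0,\qquad\mu(A_i)\geq m_i+\delta.
\end{equation}

Fix a smooth function $\chi_0$ with $\chi_0=0$ on $(-\infty,0]$, $\chi_0=1$ on $[1,\infty)$, and $\chi_0'>0$ on $(0,1)$. For $0<\eta<\eta_0$ put $\chi(s):=\chi_0(s/\eta)$. Below, $c$ and $C$ denote positive constants independent of $\e$ and $\eta$. The constants $c_\e$ and $C_\e$ may depend on $\e$, but not on $\eta$.

Consider triples $(p,b,u)$, where $(p,b)\in\mathcal C_\e$ and $u=(u_{ij})_{i\neq j}$ is a family of $1$-Lipschitz functions on $M$ with
\begin{equation}\label{anti}
u_{ij}+u_{ji}=-r_{ij}.
\end{equation}
Set
\[
\Phi_i:=\prod_{j\neq i}\chi(u_{ij}),\qquad a_i:=\int_M\Phi_i\,d\mu,\qquad U_i:=\{\Phi_i>0\}.
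\]
Then $\mu(U_i)\geq a_i$. Since $u_{ij}>0$ on $U_i$ and $u_{ij}<-r_{ij}$ on $U_j$, we have
\begin{equation}\label{sepU}
d(U_i,U_j)\geq r_{ij}.
\end{equation}
Among the triples with $a_i>m_i$ for all $i$, we maximize
\[
J:=\prod_{i=0}^k\big(a_i-m_i(p,b)\big).
\]

Take the configuration in (\ref{start}), put $u_{ij}:=\eta_0-d(\cdot,A_i)$ for $i<j$, and define $u_{ji}$ by (\ref{anti}). Then $\Phi_i=1$ on $A_i$, so $\sup J\geq\tau:=\delta^{k+1}$.

Each factor of $J$ is at most $1$, so $J\geq\tau$ implies $a_i-m_i\geq\tau$ for all $i$. Normalize so that $p_0'=0$ and $b_0=0$. Lemma \ref{reduce}, applied to the sets $U_i$, shows that every triple with $J\geq\tau$ satisfies
\begin{equation}\label{bounds}
|p_i|+|b_i|\leq C,\qquad r_{ij}\geq c,\qquad c\leq m_i\leq1-\tau.
\end{equation}
Moreover $|u_{ij}|\leq\diam M$, because $u_{ij}$ changes sign. By the Arzel\`a--Ascoli theorem the maximum is attained.

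From now on $(p,b,u)$ is a maximizer. We write $\partial_j\Phi_i$ for the derivative of the product $\Phi_i$ with respect to its argument $u_{ij}$, and put
\[
\lambda_i:=\frac1{a_i-m_i}\in[1,1/\tau],\qquad\rho_{ij}:=\lambda_i\,\partial_j\Phi_i,\qquad F_{ij}:=\int_M\rho_{ij}\,d\mu.
\]
The function $\rho_{ij}$ is Lipschitz and satisfies $0\leq\rho_{ij}\leq C/\eta$. It is positive exactly on $U_i\cap\{u_{ij}<\eta\}$.

Since $b$ is a critical point of $\log J$, Lemma \ref{model} applies with these $\lambda_i$. Let $G_{ij}$ be as in that lemma. The sum $\sum_{j\neq 0}\sigma_{0j}$ is the Gaussian perimeter of $D_0$. By (\ref{bounds}) and the Gaussian isoperimetric inequality it is bounded below. Hence
\begin{equation}\label{G}
G_{ij}\leq C,\qquad\sum_{i<j}G_{ij}r_{ij}\geq c.
\end{equation}

\begin{claim}\label{coupling}
We have $F_{ij}=F_{ji}\leq C$. For almost every $x$ with $\rho_{ij}(x)>0$ there is $y\in U_j$ such that
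\[
u_{ij}(x)-u_{ij}(y)=d(x,y)\in[r_{ij},r_{ij}+2\eta].
\]
\end{claim}

\begin{proof}
Let $v$ be $1$-Lipschitz. Replace $u_{ij}$ by $(1-t)u_{ij}+tv$, and change $u_{ji}$ according to (\ref{anti}). Differentiating $\log J$ at $t=0+$ gives
\begin{equation}\label{EL}
\int_M(v-u_{ij})(\rho_{ij}-\rho_{ji})\,d\mu\leq0.
\end{equation}
The choices $v=u_{ij}\pm1$ give $F_{ij}=F_{ji}$.

By (\ref{EL}) and duality, some coupling of $\rho_{ij}\mu$ and $\rho_{ji}\mu$ is concentrated on the pairs $(x,y)$ with $\rho_{ij}(x)>0$, $\rho_{ji}(y)>0$ and
\[
d(x,y)=u_{ij}(x)-u_{ij}(y)=r_{ij}+u_{ij}(x)+u_{ji}(y).
\]
The last two terms lie in $(0,\eta)$, which proves the second assertion. In particular almost every point of $\{\rho_{ij}>0\}$ is $c$-regular for $u_{ij}$. By Lemma \ref{layer}(1) this set has measure at most $C\eta$, so $F_{ij}\leq C$.
\end{proof}

\begin{claim}\label{balance}
The vectors $\xi_i:=\sum_{j\neq i}(F_{ij}-G_{ij})n_{ij}$ satisfy $|\xi_i|\leq C\e$. Moreover
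\[
\Big|\sum_{i<j}(F_{ij}-G_{ij})r_{ij}\Big|\leq C\e.
\]
\end{claim}

\begin{proof}
Vary the points $p_i'$. Keep $b$ and the functions $u_{ij}$ with $i<j$ fixed, and define $u_{ji}$ by (\ref{anti}). Then $\sum_i\lambda_i\dot a_i=-\sum_{i<j}F_{ij}\dot r_{ij}$. By maximality and Lemma \ref{model}(1),
\[
0=\sum_{i<j}(F_{ij}-G_{ij})\ip{n_{ij}}{\dot p_i-\dot p_j}=\sum_i\ip{\xi_i}{\dot p_i}.
\]
So the $\R^{N_0}$-component of each $\xi_i$ vanishes. The $\R^{k+1}$-component of $n_{ij}$ has length $\sqrt2\,\e/r_{ij}\leq C\e$, and $F_{ij},G_{ij}\leq C$. Hence $|\xi_i|\leq C\e$. The sum in the second assertion equals $\sum_i\ip{\xi_i}{p_i}$, and the $p_i$ are bounded by (\ref{bounds}).
\end{proof}

We now apply the curvature-dimension condition to the couplings of Claim \ref{coupling}.

\begin{claim}\label{ricci}
We have
\[
\sum_i\lambda_i\sum_{j,l\neq i}\int_M\partial_j\partial_l\Phi_i\,\ip{\nabla u_{ij}}{\nabla u_{il}}\,d\mu\geq K\sum_{i<j}F_{ij}r_{ij}.
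\]
\end{claim}

\begin{proof}
By (\ref{heat}) we may take $v=e^{Kt}P_tu_{ij}$ in (\ref{EL}). Divide by $t$ and let $t\to0$. Since $u_{ij}$ and $\rho_{ij}-\rho_{ji}$ are Lipschitz, we obtain
\[
\int_M\ip{\nabla u_{ij}}{\nabla(\rho_{ij}-\rho_{ji})}\,d\mu\geq K\int_Mu_{ij}(\rho_{ij}-\rho_{ji})\,d\mu\geq KF_{ij}r_{ij}.
\]
In the last step we used that $u_{ij}>0$ where $\rho_{ij}>0$, and that $u_{ij}<-r_{ij}$ where $\rho_{ji}>0$. Now sum over $i<j$, and use
\[
\nabla u_{ji}=-\nabla u_{ij},\qquad\nabla\rho_{ij}=\lambda_i\sum_{l\neq i}\partial_j\partial_l\Phi_i\,\nabla u_{il}.\qedhere
\]
\end{proof}

\begin{claim}\label{corner}
If $\eta$ is small enough in terms of $\e$, then for all $i$ and all $j,l\neq i$,
\[
\int_M\partial_j\partial_l\Phi_i\,\big(\ip{\nabla u_{ij}}{\nabla u_{il}}-\ip{n_{ij}}{n_{il}}\big)\,d\mu\leq C_\e\eta.
\]
\end{claim}

\begin{proof}
Let $j=l$. Wherever $\partial_j^2\Phi_i\neq0$ we have $\rho_{ij}>0$. By Claim \ref{coupling}, $|\nabla u_{ij}|=1$ at almost every such point, so the integral is zero.

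Let $j\neq l$. Then $0\leq\partial_j\partial_l\Phi_i\leq C/\eta^2$, and where this function is positive, so are $\rho_{ij}$ and $\rho_{il}$. For almost every such point $x$, Claim \ref{coupling} provides $y\in U_j$ and $z\in U_l$. Minimal geodesics from $x$ to $y$ and to $z$ start in the directions $-\nabla u_{ij}(x)$ and $-\nabla u_{il}(x)$. By (\ref{sepU}) we have $d(y,z)\geq r_{jl}$. Hence (\ref{top}) and (\ref{bounds}) give
\begin{align*}
\ip{\nabla u_{ij}}{\nabla u_{il}}(x)&\leq\frac{d(x,y)^2+d(x,z)^2-r_{jl}^2}{2\,d(x,y)\,d(x,z)}\\
&\leq\frac{r_{ij}^2+r_{il}^2-r_{jl}^2}{2r_{ij}r_{il}}+C\eta=\ip{n_{ij}}{n_{il}}+C\eta.
\end{align*}
So the integrand is at most $C/\eta$ almost everywhere.

Let $E$ be the set on which the integrand is positive. For fixed $\e$, the points $p$ range over a compact family of affinely independent tuples, so $|\ip{n_{ij}}{n_{il}}|\leq1-2c_\e$. Almost everywhere on $E$ the two inner products differ by at most $C\eta$. For small $\eta$ we thus have $|\ip{\nabla u_{ij}}{\nabla u_{il}}|\leq1-c_\e$ almost everywhere on $E$. Lemma \ref{layer}(2) gives $\mu(E)\leq C_\e\eta^2$, and the claim follows.
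\end{proof}

For $w\in\R^N$, replace $u_{ij}$ by $u_{ij}+\ip w{n_{ij}}$ and $b$ by $b^w$, keeping $p$ fixed. This preserves (\ref{anti}), so $\log J$ has a local maximum at $w=0$. By Lemma \ref{model}(2) we have $\lambda_i\nabla_w(a_i-m_i)=\xi_i$ at $w=0$. Therefore
\begin{equation}\label{second}
0\geq\Delta_w\log J=\sum_i\lambda_i\Delta_wa_i-\sum_{i<j}G_{ij}r_{ij}-\sum_i|\xi_i|^2.
\end{equation}
On the other hand, Claims \ref{ricci} and \ref{corner} give
\[
\sum_i\lambda_i\Delta_wa_i=\sum_i\lambda_i\sum_{j,l\neq i}\ip{n_{ij}}{n_{il}}\int_M\partial_j\partial_l\Phi_i\,d\mu\geq K\sum_{i<j}F_{ij}r_{ij}-C_\e\eta.
\]
Insert this in (\ref{second}), and apply Claim \ref{balance} and (\ref{G}). We obtain
\[
(K-1)c\leq(K-1)\sum_{i<j}G_{ij}r_{ij}\leq C\e+C_\e\eta.
\]
Since $K>1$, this is false if we choose first $\e$ and then $\eta$ small enough. The theorem is proved.
\end{proof}

\section{Conjecture}

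Theorem \ref{main} does not involve the dimension of $M$. In a fixed dimension we expect the round sphere to be extremal. Let $k\leq n+1$, and inscribe a regular $k$-simplex in a great $(k-1)$-sphere of the unit sphere $S^n$. Its vertices divide $S^n$ into $k+1$ congruent Voronoi cells. Let $v_{n,k}(r)$ be the normalized volume of the set of points of one cell whose distance from the other cells is at least $r/2$.

\begin{conj}
Let $M$ be a closed $n$-dimensional Riemannian manifold of sectional curvature at least $1$, where $n\geq2$, and let $k\leq n+1$. Among any $k+1$ Borel subsets of $M$ at mutual distances at least $r>0$, one has normalized volume at most $v_{n,k}(r)$.
\end{conj}

For $k=1$ this follows from the L\'evy--Gromov inequality. For general $k$, rescaling Remark \ref{rem}(1) gives the bound $g_0(r\sqrt{n-1},0)$. For fixed $k$ and $s$ we have $v_{n,k}(s/\sqrt{n-1})\to g_0(s,0)$ as $n\to\infty$. So the conjecture holds asymptotically at the scale on which the measure concentrates.

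The sectional curvature entered our proof only through Claim \ref{corner}, at points where one set faces two others. We do not know whether $\CD(1,\infty)$ alone implies the inequality of Theorem \ref{main} when $k\geq2$.

\end{document}
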